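# The minimax risk of an arbitrary convex class in an arbitrary norm

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine, up to a logarithmic factor, the minimax risk of recovering an element of any compact convex class from any $m$ noisy linear measurements, in any norm and at any noise level. The risk is given by a local entropy number, which at zero noise is the diameter of information of optimal recovery. For symmetric classes the factor is $O(\log m)$, and this is sharp. For these classes, minimax estimation is also equivalent, up to $O(\log m)$, to optimal recovery under deterministic noise, and one convex program is near-minimax at all noise levels. This second logarithm is necessary up to a factor $\log\log m$. The method also extends the Le Cam–Birgé–Yang–Barron theory for convex models from Hellinger loss to every norm loss.

## 1. Introduction

Let $K$ be a nonempty compact convex subset of a real normed space $V$. Let $N:V\to\mathbb R^m$ be continuous and linear, and let the loss $\|\cdot\|$ be any continuous seminorm on $V$. We observe $y=Nf+\sigma g$, where $f\in K$ and $g$ is standard Gaussian. The minimax risk is
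$$R(\sigma)=\inf_{\hat f}\sup_{f\in K}\mathbb E\|f-\hat f(y)\|.$$
Point sampling is the case $V=C(\overline\Omega)$, $Nf=(f(x_i))_{i\le m}$. Linear inverse problems and the estimation of a linear image of $f$ are also covered.

DeVore, Nowak, Parhi, Petrova and Siegel [4] sought rates that are uniform in $\sigma$ and reduce to the optimal recovery rate at $\sigma=0$. They found such rates, up to constants, for Besov balls with $L_q$ loss in their primary parameter range. Two general questions lie behind their work. What determines $R(\sigma)$ for an arbitrary model class? Is minimax estimation always an optimal recovery problem?

### Previous results

The general answers known to us restrict either the loss or the class.

* **The loss is the statistical distance.** For Hellinger loss, or for $\|f\|=|Nf|$, rates are governed by metric entropy (Le Cam [13], Birgé [1], Yang–Barron [20]). Neykov [15] obtained the Euclidean rate up to constants for every bounded convex set. Recent algorithmic work such as [16] also concerns Euclidean loss.
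* **The target is scalar.** For a linear functional on a convex class, the rate is a modulus of continuity (Donoho–Liu [7], Polyanskiy–Wu [18]). Donoho [5] identified this problem with optimal recovery. Sup-norm loss over $\nu$ functionals follows up to a factor $\sqrt{\log\nu}$.
* **The geometry is special.** Juditsky and Nemirovski [11, 12] determine the risk up to logarithms for arbitrary $N$ when both $K$ and the dual ball of the loss are spectratopes. Linear estimators are then near-optimal, so this does not cover $\ell_1$-type classes. Sharp results are also known for ellipsoids with quadratic loss [17] and for unconstrained mean estimation in any norm [3]. Nemirovski [14] and Donoho–Johnstone–Kerkyacharian–Picard [6] reduced estimation over Sobolev and Besov balls to deterministic noise models.

We remove these restrictions, at the cost of logarithmic factors.

### Results

Throughout, $|\cdot|$ is the Euclidean norm, $c,C>0$ are absolute constants, and
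$$L=1+\lfloor\log_2m\rfloor .$$
For $A\subset V$, let $e_k(A)$ be the infimum of those $\varepsilon$ for which $A$ is a union of $2^{k-1}$ sets of $\|\cdot\|$-diameter at most $\varepsilon$. Up to a factor 2, this is the usual entropy number. Define
$$F(\sigma)=\max_{1\le k\le m}\ \sup_{f_0\in K}\ e_k\big(\{f\in K:\ |N(f-f_0)|\le\sigma\sqrt k\}\big),$$
and put $K_\delta=\{f\in K:|Nf|\le\delta\}$.

**Theorem 1 (the minimax risk).** For all $K$, $N$, $\|\cdot\|$ and $\sigma\ge0$,
$$\tfrac1{64}F(\sigma)\le R(\sigma)\le104\,L^{3/2}F(\sigma).$$
If $K=-K$, then
$$R(\sigma)\le6\sum_{j=0}^{L-1}e_{2^j}\big(K_{\sigma2^{j/2}}\big)\le6L\,F(\sigma).\tag{1}$$

The lower bound is Fano's inequality, and the upper bounds are new. They show that Fano's method is always nearly tight for convex classes. The quantity $F(0)$ is the diameter of information, and $F(0)/2\le R(0)\le F(0)$. Taking the infimum over sampling sites gives the noise-level-aware rate of [4], up to the stated logarithms, for every compact convex class in $C(\overline\Omega)$.

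For a norm $\psi$ on $\mathbb R^m$, the optimal recovery error under deterministic noise is
$$\mathrm{OR}_\psi(\sigma)=\inf_{\hat f}\ \sup_{f\in K,\ \psi(\xi)\le\sigma}\|f-\hat f(Nf+\xi)\|.$$
Call $\psi$ *admissible* if $\mathbb E\psi(g)\le1$. We use minimum-distance estimators, as in [12, 14]:
$$\hat f_\psi(y)\in\operatorname*{argmin}_{f\in K}\psi(y-Nf).$$

**Theorem 2 (estimation is optimal recovery).** Let $K=-K$. There is an admissible norm $\psi\le|\cdot|$ such that
$$\|f-\hat f_\psi(Nf+\xi)\|\le CL\,F(\psi(\xi))\qquad\text{for all }f\in K,\ \xi\in\mathbb R^m.\tag{2}$$
For this norm and all $\sigma\ge0$,
$$\tfrac14R(\sigma)\le\mathrm{OR}_\psi(\sigma)\le CL\,R(\sigma).$$
The first inequality holds for every admissible norm.

The estimator does not use $\sigma$. Under Gaussian noise of any level $\sigma$, (2) and Gaussian concentration give
$$\mathbb P\big(\|f-\hat f_\psi\|>CL(1+t)R(\sigma)\big)\le e^{-t^2/2},\qquad t\ge0.$$

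**Theorem 3 (the logarithms are necessary).**

(a) For every $m$ there is a symmetric problem with $R(1)\ge cL$ and $F(1)\le C$.

(b) For infinitely many $m$ there is a symmetric problem with $R(1)\le6$ and $\mathrm{OR}_\psi(1)\ge c\log m/\log\log m$ for every admissible $\psi$.

Part (b) shows that Donoho's constant-factor correspondence for functionals fails for general losses, whichever admissible norm models the noise.

Our last theorem concerns $n$ independent observations, with minimax risk $R_n$, in two settings.

* **Regression.** Let $\lambda$ be a probability measure and $A:V\to L_2(\lambda)$ a continuous linear map with $|Af|\le1$ a.e. for $f\in K$. We observe $(x_i,Af(x_i)+g_i)$, with $x_i\sim\lambda$ and independent standard Gaussian errors. Put $\rho(f,f_0)=\|A(f-f_0)\|_{L_2(\lambda)}$. This includes covariate shift.
* **Convex models.** We observe $X_i\sim P_f$, where $f\mapsto P_f$ is affine and continuous in total variation. Put $\rho(f,f_0)=H(P_f,P_{f_0})$, where $H^2(P,Q)=\int(\sqrt{dP}-\sqrt{dQ})^2$. This includes density estimation, mixtures and deconvolution.

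Sample spaces are standard Borel. For real $n>0$, define
$$F_n=\sup_{k\ge1}\ \sup_{f_0\in K}e_k\big(\{f\in K:\rho(f,f_0)^2\le k/n\}\big).$$

**Theorem 4 (independent observations).**

(a) In regression, $cF_n\le R_n\le C\log^{3/2}(2n)F_n$.

(b) In a convex model, $R_n\le C\log^2(2n)F_n$. If some $f_*\in K$ satisfies $P_f\le\Lambda P_{f_*}$ for all $f\in K$, then $R_n\ge cF_n/\log(2\Lambda)$.

(c) In both settings, $R_n\le CF_{\sqrt n}$.

By (c), only a constant is lost in the upper bound when $F_n$ decays like a power of $\log n$.

Here is an application to a nonsymmetric class. For $q=2$ the rate is known [10].

**Corollary 5.** Let $K$ be the convex functions $(0,1)^d\to[-1,1]$, observed by regression with uniform design. For $L_q$ loss with $2\le q<\infty$,
$$R_n=n^{-\min\{2/(d+4),\,1/q\}+o(1)}.$$

### Method

We use a form of Dudley's chaining. We repeatedly quantize a random error vector and replace it by its conditional mean. Convexity keeps conditional means in the class. A conditional mean based on $k$ bits can move only about $\sigma\sqrt k$ in the observation space, so it lies in a local set and can be quantized again with fewer bits.

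The use of the chain rule for information goes back to Yang and Barron [20]. Choosing a good observation time by averaging is familiar from stochastic localization [8].

## 2. Preliminaries

Shrinking towards $f_0$ shows that multiplying the radius of a set $\{f\in K:|N(f-f_0)|\le\delta\}$ by $a\ge1$ multiplies its entropy numbers by at most $a$. In particular, $F(\sigma)$ is nondecreasing and $F(\sigma)/\sigma$ is nonincreasing.

Any finite subset of $A$ can be split into $2^{k-1}$ groups of diameter at most $e_k(A)$. No slack is needed, because there are only finitely many splittings.

**Lemma 6 (Fano).** Let $\mathbb P_f$ be the law of the data. Suppose that $A\subset K$ and that a probability measure $Q$ satisfies $\mathrm{KL}(\mathbb P_f\|Q)\le k/24$ for all $f\in A$. Then the minimax risk is at least $e_k(A)/16$.

*Proof.* Let $0<\varepsilon<e_k(A)$. Then $A$ contains $M=2^{k-1}+1$ points $f_i$ with mutual distances greater than $\varepsilon/2$. Note that $\log M\ge k/2$.

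For any estimator, the events $B_i=\{\|\hat f-f_i\|\le\varepsilon/4\}$ are disjoint, so $Q(B_i)\le1/M$ for some $i$. Apply the inequality $\mathbb E_PT\le\mathrm{KL}(P\|Q)+\log\mathbb E_Qe^T$ to $T=1_{B_i}\log M$:
$$\mathbb P_{f_i}(B_i)\log M\le\tfrac k{24}+\log(2-1/M)\le\big(\tfrac1{12}+\tfrac23\big)\log M.$$
Hence the risk at $f_i$ is at least $\frac14\cdot\frac\varepsilon4$. ∎

**Lemma 7 (averaging).** Let $J\ge1$ and $z\in V$ be random, with finitely many values. If the values of $z$ form a set of diameter at most $\varepsilon$, then
$$\mathbb E\|Jz\|\le\|\mathbb E[Jz]\|+\varepsilon\,\mathbb EJ.$$

*Proof.* The point $\bar z=\mathbb E[Jz]/\mathbb EJ$ is a convex combination of the values of $z$. Thus $\|z\|\le\|\bar z\|+\varepsilon$. Multiply by $J$ and take expectations. ∎

## 3. Chaining the posterior

Let $(P_f)_{f\in K}$ be probability measures that depend continuously on $f$ in total variation. For a finitely supported prior $\pi$ on $K$, write $\bar\pi$ for its mean and $P_\pi=\sum_f\pi(f)P_f$. Let $D:K\times K\to[0,\infty)$ be continuous, and assume:

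* **(A)** $D(f_0+t(f-f_0),f_0)\le tD(f,f_0)$ for $0\le t\le1$.
* **(B)** $D(\bar\pi,\bar\pi')\le H^2(P_\pi,P_{\pi'})$ for all finitely supported $\pi,\pi'$.

Put
$$\mathcal E_k(\delta)=\sup_{f_0\in K}e_k\big(\{f\in K:D(f,f_0)\le\delta\}\big).$$
Given a finitely supported prior, draw $f$ from it and then draw $X_1,\dots,X_n$ independently from $P_f$. Write $X^t=(X_1,\dots,X_t)$ and $\bar f_t=\mathbb E[f\mid X^t]$.

The next lemma says that a few bits of side information rarely move the posterior mean far. It is essential that these bits may depend on future observations.

**Lemma 8.** Let $W$ take at most $M$ values and have any joint distribution with $(f,X^n)$. Then
$$\sum_{t=0}^{n-1}\mathbb E\,D\big(\mathbb E[f\mid W,X^t],\bar f_t\big)\le4\log M.$$

*Proof.* Fix $t$. Let $\pi$ and $\pi'$ be the conditional laws of $f$ given $(W,X^t)$ and given $X^t$, respectively. Let $Q$ and $Q^f$ be the conditional laws of $X_{t+1}$ given $(W,X^t)$ and given $(f,W,X^t)$, respectively.

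The law of $X_{t+1}$ given $X^t$ is $P_{\pi'}$. Since $H^2\le\mathrm{KL}$,
$$\mathbb EH^2(Q,P_{\pi'})\le I(W;X_{t+1}\mid X^t).$$
The law of $X_{t+1}$ given $(f,X^t)$ is $P_f$. The pair $(Q,P_\pi)$ is the $\pi$-average of the pairs $(Q^f,P_f)$. By joint convexity of $H^2$,
$$\mathbb EH^2(Q,P_\pi)\le\mathbb EH^2(Q^f,P_f)\le I(W;X_{t+1}\mid f,X^t).$$
Summed over $t$, the two right-hand sides equal $I(W;X^n)$ and $I(W;X^n\mid f)$. Each is at most $\log M$. Finally, (B) and the triangle inequality give
$$D(\bar\pi,\bar\pi')\le2H^2(Q,P_\pi)+2H^2(Q,P_{\pi'}).\qquad∎$$

**Proposition 9.** Let $r,b\ge1$, $n\ge rb$ and $1=k_0\le k_1\le\dots\le k_r$ be integers. Assume (A), (B) and

* **(C)** $\mathbb ED(f,\bar f_b)\le2k_r/b$ for every finitely supported prior.

Then
$$R_n\le26\sum_{j=0}^{r-1}\mathcal E_{k_j}(k_{j+1}/b).$$
Condition (C) is automatic when $k_r\ge b$, since (B) gives $D\le2$.

*Proof.* **Step 1: reduction to finite priors.** It suffices to bound the risk of the posterior mean for each finitely supported prior. Indeed, for a finite set $K'\subset K$, the minimax theorem then gives an estimator with values in $\operatorname{conv}K'$ that obeys the same bound on all of $K'$, up to an arbitrarily small error.

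The loss of a $K$-valued estimator is at most $\operatorname{diam}K$, and $f\mapsto P_f^{\otimes n}$ is uniformly continuous in total variation. The risk functions of such estimators are therefore equicontinuous. Taking $K'$ to be a sufficiently fine net extends the bound to $K$.

**Step 2: a second posterior sample.** Fix a finitely supported prior. Given $X^n$, draw $f'$ from the posterior, independently of $f$, and set $h=f-f'$. Then $(f',X^n)$ has the same law as $(f,X^n)$. Consequently Lemma 8 applies to $f'$ as well, with the same $\bar f_t$, and
$$\mathbb E[h\mid X^t]=0\quad(t\le n),\qquad\mathbb E\|f-\bar f_n\|\le\mathbb E\|h\|.\tag{3}$$
Define
$$\Phi(W,t)=\mathbb E\big\|\mathbb E[h\mid W,X^t]\big\|.$$
By Jensen's inequality, $\Phi(W,t)$ is nondecreasing in $t$.

**Step 3: the chain.** Put $\delta_j=k_{j+1}/b$ and $W_r=(f,f')$. For $j=r-1,\dots,0$ we choose a deterministic time $t_j$, and then a variable $W_j$ with at most $4^{k_j-1}$ values.

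Given $W_{j+1}$, we choose $t_j$ so that the points
$$u=\mathbb E[f\mid W_{j+1},X^{t_j}],\qquad u'=\mathbb E[f'\mid W_{j+1},X^{t_j}],\qquad f_0=\bar f_{t_j}$$
satisfy
$$\mathbb E[D(u,f_0)+D(u',f_0)]\le12\delta_j.\tag{4}$$
For $j=r-1$, take $t_j=b$ and use (C). For $j<r-1$, Lemma 8 bounds the sum of the left side of (4) over all times by $8k_{j+1}\log4\le12k_{j+1}$. So one of the $b$ times with
$$(r-1-j)b\le t_j<(r-j)b$$
satisfies (4). These choices give $t_{r-1}\le\dots\le t_0\le n$.

Now set
$$J=\max\Big\{1,\frac{D(u,f_0)}{\delta_j},\frac{D(u',f_0)}{\delta_j}\Big\},\qquad v=f_0+\frac{u-f_0}J,\qquad v'=f_0+\frac{u'-f_0}J.$$
Then $\mathbb EJ\le13$ and $u-u'=J(v-v')$. By convexity of $K$ and (A), both $v$ and $v'$ lie in $\{w\in K:D(w,f_0)\le\delta_j\}$.

Given $X^{t_j}$, the centre $f_0$ is fixed, and the possible values of $v$ and $v'$ form a finite list indexed by the values of $W_{j+1}$. Split this list into $2^{k_j-1}$ groups of diameter at most $\mathcal E_{k_j}(\delta_j)$. Taking the first valid splitting in a fixed enumeration makes the choice measurable. Let $W_j$ be the pair of group labels of $v$ and $v'$.

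Given $(W_j,X^{t_j})$, the vector $v-v'$ ranges over a set of diameter at most $2\mathcal E_{k_j}(\delta_j)$. Since $W_j$ is a function of $(W_{j+1},X^{t_j})$,
$$\mathbb E[u-u'\mid W_j,X^{t_j}]=\mathbb E[h\mid W_j,X^{t_j}].$$
Lemma 7, applied conditionally on $(W_j,X^{t_j})$, therefore yields
$$\Phi(W_{j+1},t_j)\le\Phi(W_j,t_j)+26\,\mathcal E_{k_j}(\delta_j).\tag{5}$$

**Step 4: summation.** We have $\Phi(W_r,t_{r-1})=\mathbb E\|h\|$, and $\Phi(W_j,t_j)\le\Phi(W_j,t_{j-1})$ for $j\ge1$. Since $k_0=1$, the variable $W_0$ is constant, so $\Phi(W_0,t_0)=0$ by (3). Summing (5) and using (3) proves the proposition. ∎

## 4. Consequences for general convex classes

For any statistic $T$, the Cauchy–Schwarz inequality gives
$$(\mathbb E_PT-\mathbb E_QT)^2\le2H^2(P,Q)\,(\mathbb E_PT^2+\mathbb E_QT^2).\tag{6}$$

**Proof of Theorem 1, except (1).** For $\sigma=0$, two elements with the same data give $R(0)\ge F(0)/2$, and interpolation by an element of $K$ gives $R(0)\le F(0)$. Let $\sigma>0$.

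For the lower bound, shrink a set in the definition of $F(\sigma)$ towards its centre $f_0$ by the factor $1/4$. On the shrunken set, $\mathrm{KL}(\mathbb P_f\|\mathbb P_{f_0})\le k/32$. Lemma 6 gives $R\ge F/64$.

For the upper bound, choose $b$ so large that $s=\sigma\sqrt{Lb}$ is at least the Euclidean diameter of $NK$. Put $n=Lb$ and $P_f=\mathcal N(Nf,s^2I)$. The mean of $n$ samples from $P_f$ is sufficient and has the law of $y$. Hence $R(\sigma)\le R_n$ by Rao–Blackwell. Set
$$D(f,f_0)=\frac{|N(f-f_0)|^2}{8s^2},\qquad r=L,\qquad k_j=2^j.$$

Condition (A) is clear. For (B), apply (6) to $T(x)=\langle w,x-Nf_*\rangle$, where $f_*\in K$ is fixed and $w$ is a unit vector along $N(\bar\pi-\bar\pi')$. Both second moments are at most $2s^2$. For (C), the posterior mean has no larger mean squared error than the sample mean, so $\mathbb ED(f,\bar f_b)\le m/(8b)\le2k_r/b$.

The constraint $D(f,f_0)\le k_{j+1}/b$ reads $|N(f-f_0)|\le4\sqrt L\,\sigma\sqrt{k_j}$. Each of the $L$ terms in Proposition 9 is thus at most $4\sqrt L\,F(\sigma)$. ∎

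**Proof of Theorem 4.** In regression, take $D=\rho^2/8$. Condition (A) is clear. Condition (B) follows from (6) with $T(x,y)=\phi(x)y$, where $\phi$ is a unit vector of $L_2(\lambda)$ along $A(\bar\pi-\bar\pi')$; the second moments are at most 2. In a convex model, take $D=\rho^2$. Then (B) is an equality, and (A) follows from convexity of $H^2$.

By shrinking, multiplying a squared radius by $a\ge1$ multiplies entropy numbers by at most $\sqrt a$ in regression, and by at most $a$ in a convex model.

Apply Proposition 9 with $r=\lceil\log_2(n+1)\rceil$, $b=\lfloor n/r\rfloor$ and $k_j=2^j$. Then $k_r\ge b$ and $k_{j+1}/b\le4rk_j/n$. This gives the upper bounds in (a) and (b), and also (c) for $n=1$.

For (c) with $n\ge2$, take $r=2$, $b=\lfloor n/2\rfloor$ and $k_j=\lceil\sqrt b\rceil^j$. Then $k_2\ge b$ and $k_{j+1}/b\le4k_j/\sqrt n$.

The lower bound in (a) follows as in Theorem 1, since the data have $\mathrm{KL}(\mathbb P_f\|\mathbb P_{f_0})=n\rho(f,f_0)^2/2$.

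For the lower bound in (b), use the inequality
$$\mathrm{KL}(P\|Q)\le\big(2+\log\|dP/dQ\|_\infty\big)H^2(P,Q)$$
from [2]. Map the set $\{f:\rho(f,f_0)^2\le k/n\}$ by
$$f\mapsto\tilde f=\tfrac12f_*+\tfrac12\big(f_0+t(f-f_0)\big),\qquad t=\frac1{12(2+\log(2\Lambda))}.$$
With $Q=P_{(f_*+f_0)/2}$, we have $dP_{\tilde f}/dQ\le2\Lambda$ and $H^2(P_{\tilde f},Q)\le tk/(2n)$. Hence $n\,\mathrm{KL}(P_{\tilde f}\|Q)\le k/24$. The map multiplies distances by $t/2$, so Lemma 6 finishes the proof. ∎

**Proof of Corollary 5.** Guntuboyina and Sen [9] proved that $e_k(K)\asymp k^{-2/d}$ in $L_s$ for every $1\le s<\infty$. Implied constants in this proof may depend on $d,q,s$.

Fix $s>q$ and write $1/q=\theta/2+(1-\theta)/s$. Split an $L_2$-ball of $K$ of radius $\sqrt{k/n}$ into $2^{k-1}$ sets of $L_s$-diameter $O(k^{-2/d})$. Hölder's inequality gives
$$F_n\lesssim\sup_{k\ge1}\ \min\{\sqrt{k/n},k^{-2/d}\}^\theta\,k^{-2(1-\theta)/d}\le\max\{n^{-\theta/2},n^{-2/(d+4)}\}.$$
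As $s\to\infty$, we have $\theta/2\to1/q$.

Conversely, the two functions $0$ and $(1-nx_1)_+$ give $F_n\gtrsim n^{-1/q}$. For a suitable $k\asymp n^{d/(d+4)}$, the class $K$ is covered by $2^{k-1}$ of the $L_2$-balls of radius $\sqrt{k/n}$ with centres in $K$. Thus $F_n\ge e_{2k-1}(K)\gtrsim n^{-2/(d+4)}$. Now apply Theorem 4(a). ∎

## 5. Symmetric classes and optimal recovery

In this section $K=-K$. For any seminorm $\psi$, compactness allows a measurable choice of $\hat f_\psi$. By its definition and the triangle inequality,
$$h=\tfrac12\big(f-\hat f_\psi(Nf+\xi)\big)\quad\text{satisfies}\quad h\in K,\quad\psi(Nh)\le\psi(\xi).\tag{7}$$

For $t\ge1$, let $\mathcal N_t$ be the set of seminorms on $\mathbb R^m$ with $\mathbb E\psi(g)\le1$ and $\psi\le|\cdot|/\sqrt t$. It is convex. By Arzelà–Ascoli, it is compact for uniform convergence on the unit sphere.

**Proposition 10.** Let $\sigma>0$ and $t\ge1$. Put $\kappa_j=\max\{2^j,t\}^{1/2}$ and $S=\sum_{j=0}^{L-1}e_{2^j}(K_{\sigma\kappa_j})$. There is $\psi\in\mathcal N_t$ such that
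$$\|h\|\le S\big(1+2\psi(Nh)/\sigma\big)\qquad\text{for all }h\in K.\tag{8}$$

*Proof.* First let $h\in K$ be random with finitely many values, and put $\tau=\max_{\psi\in\mathcal N_t}\mathbb E\psi(Nh)$. We claim that
$$\mathbb E\|h\|\le S(1+2\tau/\sigma).\tag{9}$$
Multiplying $h$ by an independent random sign, we may assume $\mathbb Eh=0$.

Put $W_L=h$. For $j=L-1,\dots,0$ we construct a function $W_j$ of $W_{j+1}$ with at most $2^{2^j-1}$ values. Write $h_j=\mathbb E[h\mid W_j]\in K$. At step $j$ we have
$$\mathbb E|Nh_{j+1}|\le2\kappa_j\tau.\tag{10}$$
For $j=L-1$, this holds because $|\cdot|/(2\kappa_j)\in\mathcal N_t$. For $j<L-1$, choose for each value $w$ of $W_{j+1}$ a unit vector $v_w$ along the corresponding value of $Nh_{j+1}$. Put $\chi(x)=\max_w|\langle v_w,x\rangle|$. Then
$$\mathbb E|Nh_{j+1}|=\mathbb E\langle v_{W_{j+1}},Nh\rangle\le\mathbb E\chi(Nh),\qquad\mathbb E\chi(g)\le\sqrt{2^{j+2}\log2}\le2\kappa_j.$$
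So $\chi/(2\kappa_j)\in\mathcal N_t$, which proves (10).

Let $J=\max\{1,|Nh_{j+1}|/(\sigma\kappa_j)\}$. Then $z=h_{j+1}/J$ lies in $K_{\sigma\kappa_j}$, and $\mathbb EJ\le1+2\tau/\sigma$. Split the values of $z$ into $2^{2^j-1}$ groups of diameter at most $e_{2^j}(K_{\sigma\kappa_j})$, and let $W_j$ be the group label. Lemma 7, applied conditionally on $W_j$, gives
$$\mathbb E\|h_{j+1}\|\le\mathbb E\|h_j\|+(1+2\tau/\sigma)\,e_{2^j}(K_{\sigma\kappa_j}).$$
Since $h_0=\mathbb Eh=0$, summation proves (9).

The expression $\mathbb E[S(1+2\psi(Nh)/\sigma)-\|h\|]$ is affine in $\psi$ and in the law of $h$. By (9) and the minimax theorem, for each finite subset of $K$ some $\psi\in\mathcal N_t$ satisfies (8) on that subset. Compactness of $\mathcal N_t$ gives one $\psi$ for all of $K$. ∎

**Proof of (1).** For $\sigma>0$, take $t=1$. By (7) and (8),
$$\mathbb E\|f-\hat f_\psi\|\le2S\big(1+2\mathbb E\psi(g)\big)\le6S.$$
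For $\sigma=0$, interpolation has error at most $e_1(K_0)$. This completes the proof of Theorem 1. ∎

To obtain one norm for all $\sigma$, we show that few noise levels matter.

**Lemma 11.** The interval $(0,\infty)$ can be partitioned into at most $CmL$ classes such that, on each class, either $F(\sigma)$ or $F(\sigma)/\sigma$ varies by a factor of at most 2.

*Proof.* Let $\omega(\sigma)=\sup_{h\in K_\sigma}\|h\|$. Symmetry and convexity give $2\omega\le F\le2\sqrt m\,\omega$. Let $p\le m$ be the dimension of the span of $NK$. If $p=0$, or if $\|\cdot\|$ vanishes on $K$, then $F$ is constant. Assume otherwise.

Choose $f_1,\dots,f_p\in K$ to maximize the volume spanned by $Nf_1,\dots,Nf_p$. Put $Tx=\sum_ix_if_i$ for $x\in\mathbb R^p$. By Cramer's rule, each $h\in K$ has $Nh=NTx$ for some $x\in[-1,1]^p$. Then $h-Tx\in(p+1)K_0$.

Let $v_i$ be orthonormal right singular vectors of $NT$, with singular values $a_i>0$. Put $w_i=\|Tv_i\|$ and
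$$G(\sigma)=\max\Big\{\omega(0),\ \max_iw_i\min\{1,\sigma/a_i\}\Big\}.$$
If $h\in K_\sigma$, the vector $x$ above satisfies $|\langle x,v_i\rangle|\le\min\{\sqrt p,\sigma/a_i\}$. Hence $\omega\le(p+1+p^{3/2})G$. Conversely, $p^{-1/2}\min\{1,\sigma/a_i\}Tv_i\in K_\sigma$, so $\omega\ge G/\sqrt p$. Therefore
$$2m^{-1/2}\le F/G\le6m^2.$$

At each $\sigma$, the value $G(\sigma)$ agrees with one of the $2p+1$ constant or linear functions $\omega(0)$, $w_i$, $w_i\sigma/a_i$. Classify $\sigma$ by such a function and by the dyadic interval containing $F(\sigma)/G(\sigma)$. ∎

**Proof of Theorem 2.** For each noise level $s>0$, let $\psi_s\in\mathcal N_L$ be given by Proposition 10 with $t=L$. By scaling, the corresponding sum satisfies
$$S\le\sum_{j<L}\max\{1,\sqrt{L/2^j}\}\,F(s)\le5L\,F(s).$$

Fix a finite set $\Sigma\subset(0,\infty)$ and partition it as in Lemma 11. From each class choose a representative $s$: its largest element if $F$ varies by a factor of at most 2 on the class, and its smallest element otherwise. By the monotonicity properties of $F$, every $\sigma$ in the class satisfies
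$$F(s)\le2F(\sigma),\qquad F(s)/s\le2F(\sigma)/\sigma.$$

Each $\psi_s$ is $L^{-1/2}$-Lipschitz. By Gaussian concentration, the maximum over the representatives obeys
$$\mathbb E\max_s\psi_s(g)\le1+\sqrt{2\log(CmL)/L}\le C_0.$$
Thus $\psi_*=C_0^{-1}\max_s\psi_s$ belongs to $\mathcal N_1$, and
$$\|h\|\le10L\,F(\sigma)\big(1+2C_0\psi_*(Nh)/\sigma\big)\qquad(h\in K,\ \sigma\in\Sigma).\tag{11}$$
By compactness of $\mathcal N_1$, a single $\psi_*$ satisfies (11) for all $\sigma>0$.

Set $\psi=\frac12(\psi_*+|\cdot|/\sqrt m)$. This is an admissible norm with $\psi\le|\cdot|$. For $\xi\ne0$, inequality (2) follows from (7) and (11) with $\sigma=\psi(\xi)$. For $\xi=0$, the estimator interpolates, so its error is at most $F(0)$. Hence $\mathrm{OR}_\psi\le CLF\le64CLR$.

Finally, let $\psi$ be any admissible norm, and put
$$\omega_\psi(\sigma)=\sup\{\|h\|:h\in K,\ \psi(Nh)\le\sigma\}.$$
Any such $h$ and its negative can both produce the data $0$, so $\mathrm{OR}_\psi(\sigma)\ge\omega_\psi(\sigma)$. By (7) and scaling,
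$$R(\sigma)\le2\,\mathbb E\max\{1,\psi(g)\}\,\omega_\psi(\sigma)\le4\,\mathrm{OR}_\psi(\sigma).\qquad∎$$

## 6. Proof of Theorem 3

### Part (a)

This is a form of the familiar gap in Sudakov's inequality. Take $K=[-1,1]^m$, $N=I$ and $\|x\|=\sum_i|x_i|/i$. Under the uniform prior on $\{\pm1\}^m$, each coordinate has Bayes absolute error at least $c$. So $R(1)\ge cL$.

Let $B$ be the Euclidean unit ball. It suffices to show that $e_k(B)\le C/\sqrt k$. With the blocks $I_j=[2^j,2^{j+1})\cap[1,m]$,
$$\|x\|\le\sum_j2^{-j/2}|x_{I_j}|.$$
For each block with $2^j\le\alpha k$, cover its Euclidean unit ball by at most $(3k/2^j)^{2^j}$ balls of radius $2^j/k$. If $\alpha$ is a small absolute constant, the product cover has at most $2^{k-1}$ members. Each member meets $B$ in a set of diameter at most
$$2\sum_{2^j\le\alpha k}\frac{2^{j/2}}k+2\sum_{2^j>\alpha k}2^{-j/2}\le\frac C{\sqrt k}.\qquad∎$$

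### Part (b)

The signal will be a path in a tree. Each step looks like noise to every admissible norm, but its support reveals the previous steps to a chi-square test.

We use Talagrand's comparison theorem [19]. If $Z$ is a symmetric random vector with $\mathbb E\exp(\langle w,Z\rangle^2/s^2)\le4$ for all unit vectors $w$, then $\mathbb E\psi(Z)\le Cs\,\mathbb E\psi(g)$ for every norm $\psi$.

Let $\ell$ be a sufficiently large integer. Put $\eta=\ell^{-5}$, $\theta=\ell^{-2}$ and $k_j=\ell^{100j}$.

**Codes.** For $k=k_j$ with $1\le j\le\ell$, there is a set $\mathcal C_j\subset\{\pm1\}^k$ of size $M=\lceil e^{\eta^2k/8}\rceil$ such that
$$|\langle z,z'\rangle|\le\eta k\quad(z\ne z'),\qquad\frac1M\sum_{z\in\mathcal C_j}e^{\eta^2\langle w,z\rangle^2/72}\le4\quad(|w|=1).\tag{12}$$

To see this, draw $M$ independent uniform sign vectors, and note that $\eta^2k\ge k^{0.9}$. The first property fails with probability at most $M^2e^{-\eta^2k/2}=o(1)$.

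For a fixed unit vector $w'$, the variable $e^{\eta^2\langle w',z\rangle^2/36}$ has mean at most 2 and is bounded by $e^{\eta^2k/36}$. By Hoeffding's inequality, its empirical mean exceeds 3 with probability at most $\exp(-e^{\eta^2k/16})$. Take a union bound over a $k^{-1/2}$-net of the sphere with at most $(3\sqrt k)^k$ points. If $w'$ is the net point nearest to $w$, then $\langle w,z\rangle^2\le2\langle w',z\rangle^2+2$. This gives the second property.

**The tree.** Its level $j$ is $T_j=\mathcal C_1\times\dots\times\mathcal C_j$, and $T_0$ consists of the root. We have $\log|T_j|\le k_j$.

Observation block $j$ has coordinates $[k_j]\times[2\ell^{10}]$. For each $u\in T_{j-1}$, choose the graph $A_u$ of a map $[k_j]\to[2\ell^{10}]$, so that distinct nodes satisfy $|A_u\cap A_{u'}|\le\eta^2k_j$. Independent uniform maps work, since by Hoeffding's inequality the failure probability is at most $\exp(2k_{j-1}-\eta^4k_j/2)<1$.

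Let $\Pi_u$ be the coordinate projection onto $A_u$. For a child $v=(u,z)$ of $u$, let $x_v$ be the unit vector obtained by placing $z/\sqrt{k_j}$ on $A_u$. Within each block,
$$|\langle x_v,x_{v'}\rangle|\le\eta\quad(v\ne v'),\qquad|\Pi_ux_v|\le\eta\quad(v\text{ not a child of }u).\tag{13}$$

**The problem.** Let $V$ be the space of real functions on $T_1\cup\dots\cup T_\ell$. A signed measure $\mu$ on the leaves defines such a function, where $\mu(u)$ is the mass of the leaves below $u$. Let $K$ consist of these functions for measures with $\sum_{v\in T_\ell}|\mu(v)|\le1$. Define
$$\|\mu\|=\sum_{j=1}^\ell\max_{u\in T_j}|\mu(u)|,\qquad N_j\mu=a_j\sum_{v\in T_j}\mu(v)x_v,\qquad a_j=\ell^{-6}\sqrt{k_j},$$
and $N=(N_1,\dots,N_\ell)$. Then $m=2\ell^{10}\sum_{j=1}^\ell k_j$, so $\ell\asymp\log m/\log\log m$.

**Deterministic noise.** Let $\psi$ be admissible. Its restriction to any coordinate subspace is admissible, by Jensen's inequality. Apply the comparison theorem to a uniform codeword with a random sign, using (12). It shows that every $u\in T_{j-1}$ has a child $v$ with
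$$\psi(a_jx_v)\le C\ell^{-6}/\eta=C/\ell.$$
Following such children from the root gives a leaf whose point mass $\mu$ has $\psi(N\mu)\le C$ and $\|\mu\|=\ell$. Taking $C\ge1$, both $\pm\mu/C$ are compatible with the data $0$. Hence $\mathrm{OR}_\psi(1)\ge\ell/C$.

**Gaussian noise.** Fix $\mu\in K$, and let $y_j$ be block $j$ of the data. For $u\in T_j$ with $1\le j<\ell$, set
$$s_u=\frac{|\Pi_uN_{j+1}\mu|}{a_{j+1}}\le1,\qquad Q_u=\frac{|\Pi_uy_{j+1}|^2-k_{j+1}}{a_{j+1}^2}.$$
Write $|\mu|$ for the total variation measure. By (13), every child $v$ of $u$ satisfies
$$|\mu(v)|-\eta\le s_u\le|\mu|(u)+\eta.\tag{14}$$

The Gaussian and chi-square tail bounds give, with probability at least $1-4e^{-2k_j}$,
$$|Q_u-s_u^2|\le C\Big(\frac{\sqrt{k_jk_{j+1}}}{a_{j+1}^2}+\frac{\sqrt{k_j}}{a_{j+1}}\Big)\le C\ell^{-38}\le\eta.$$
By a union bound, this holds for all $u$ on an event $\mathcal G$ of probability at least $1-1/\ell$.

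Flag $u$ if $Q_u\ge\theta^2/2$. For a flagged $u\in T_j$, let $\hat\mu(u)$ be $\langle x_u,y_j\rangle/a_j$, clipped to $[-1,1]$. At all other nodes, including the leaves, put $\hat\mu(u)=0$. We bound the contributions to the risk separately.

*Flagged nodes.* On $\mathcal G$, a flagged node has $|\mu|(u)\ge\theta/4$ by (14). So at most $4\ell^2$ nodes are flagged on each level. The flags on level $j$ depend only on $y_{j+1}$, which is independent of $y_j$. Given any set of at most $4\ell^2$ flags, (13) bounds the expected largest error at these nodes by $\eta+4\ell^2/a_j\le1/\ell$. The total contribution is at most 1.

*Unflagged internal nodes.* On $\mathcal G$, every child $v$ of an unflagged node has $|\mu(v)|\le\theta$, again by (14). Choose at most one unflagged node $u_j$ on each level $j<\ell$. From the leaves below $u_j$, remove those below any child of $u_j$ that equals, or is an ancestor of, another chosen node. Call the remaining set $B_j$. These sets are disjoint, and at most $\ell$ children are removed for each $j$. Hence
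$$\sum_j|\mu(u_j)|\le\sum_j\big(|\mu|(B_j)+\ell\theta\big)\le2.$$

*The remainder.* The leaves contribute at most 1. The loss never exceeds $2\ell$, so the complement of $\mathcal G$ contributes at most 2.

Altogether, $R(1)\le6$. ∎

## 7. Scope

Convexity cannot be dropped from Theorem 1. For $m\ge2$, let
$$K=\{0\}\cup\{(x,1):x\in\{\pm m^{-1/4}\}^m\},\qquad N(x,s)=x,\qquad\|(x,s)\|=|s|.$$
Then $F(1)=0$. The uniform mixture over the nonzero elements has chi-square divergence $\cosh(m^{-1/2})^m-1\le\sqrt e-1$ from pure noise. So $R(1)\ge c$.

Two questions remain open. We do not know whether $L^{3/2}$ can be lowered to $L$ for nonsymmetric classes. Also, the norm in Theorem 2 is obtained by a minimax argument, and we make no claim that it can be computed efficiently.
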